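\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{exttheo}{Theorem}
\renewcommand{\theexttheo}{\Alph{exttheo}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Maximal Strichartz norm for mass-critical NLS]{The maximal Strichartz norm for mass-critical NLS in the whole scattering range}
\author{Claude}
\date{Autonomous unpublished manuscript}

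\begin{document}

\begin{abstract}
Consider the supremum of the space-time $L^{2+4/N}$ integral over the solutions of the mass-critical nonlinear Schr\"odinger equation in $\RR^N$ with a given mass. Duyckaerts, Merle and Roudenko proved that it is attained if the mass is small.

We prove that it is attained whenever it is finite: in every dimension, for all masses in the defocusing case and for all masses below that of the ground state in the focusing case. For $N\leq 15$ we also show that the focusing maximum diverges as the inverse square root of the mass deficit, and we find the exact constant.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the mass-critical Schr\"odinger equation
\begin{equation}\label{CP}
i\partial_tu+\tfrac12\Delta u+\gamma|u|^{\frac4N}u=0,\qquad u_{\restriction t=0}=f\in L^2(\RR^N),
\end{equation}
where $N\geq1$ and $\gamma=+1$ (focusing) or $\gamma=-1$ (defocusing). The problem is locally well-posed \cite{CW}, and the mass $M(u)=\|u(t)\|_2^2$ is conserved. We set
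\[
p=2+\frac4N,\qquad S(u)=\iint|u|^p\,dt\,dx,\qquad I(\delta)=\sup_{\|f\|_2=\delta}S(u),
\]
the integral being taken over the maximal interval of existence. If $S(u)$ is finite, then $u$ is global and scatters in $L^2$. The equation, $M$ and $S$ are invariant under the maps
\begin{equation}\label{sym}
u\longmapsto \lambda^{-\frac N2}e^{i\theta+ix\cdot\xi_0-\frac i2t|\xi_0|^2}\,u\Big(\frac{t-t_0}{\lambda^2},\frac{x-x_0-t\xi_0}{\lambda}\Big).
\end{equation}

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of
\[
\tfrac12\Delta Q-Q+Q^{p-1}=0 .
\]
Put $\delta_*=\|Q\|_2$ if $\gamma=1$, and $\delta_*=+\infty$ if $\gamma=-1$.

\begin{exttheo}[Dodson \cite{Ddef,Dfoc}]\label{T:A}
If $\delta<\delta_*$, then $S$ is bounded on the set of solutions with $\|f\|_2\leq\delta$.
\end{exttheo}

Duyckaerts, Merle and Roudenko \cite{DMR} proved that $I(\delta)$ is attained for small $\delta$. For $N=1,2$ and small $\delta$, they also proved uniqueness of the maximizer up to symmetries, and computed the first two terms of $I(\delta)$ as $\delta\to0$. They noted that existence at a larger mass would follow from scattering together with strict superadditivity of $I$. They obtained the latter by comparison with the linear equation, which requires small data.

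Our first result removes the smallness assumption.

\begin{theo}\label{T:main}
Let $N\geq1$, $\gamma=\pm1$ and $0<\delta<\delta_*$. Then $I(\delta)$ is attained. Every sequence of solutions with $M(u_n)=\delta^2$ and $S(u_n)\to I(\delta)$ has a subsequence which, after transformations \eqref{sym}, converges to a maximizer in $L^\infty_tL^2_x\cap L^p_{t,x}$. Moreover,
\begin{equation}\label{strict}
I(\alpha)+I(\beta)<I(\delta)\qquad\text{if }\alpha,\beta>0,\quad\alpha^2+\beta^2=\delta^2.
\end{equation}
\end{theo}

The second one describes $I$ at the upper end of the focusing range.

\begin{theo}\label{T:asympt}
Let $\gamma=1$ and $1\leq N\leq15$. Then, as $\delta\uparrow\|Q\|_2$,
\begin{equation}\label{asympt}
I(\delta)=\frac{K_N+o(1)}{\sqrt{\|Q\|_2^2-\delta^2}},\qquad K_N=\frac{\pi}{\sqrt2}\,\|Q\|_p^p\,\|xQ\|_2 .
\end{equation}
The lower bound in \eqref{asympt} holds for every $N\geq1$.
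\end{theo}

\begin{remark}
The range in Theorem \ref{T:main} is optimal. If $\gamma=1$ and $\delta\geq\|Q\|_2$, then $I(\delta)=\infty$: the solution with data $aQ$ is $e^{it}Q$ for $a=1$, and it blows up for $a>1$ by the virial identity.
\end{remark}

\begin{remark}
For $N=1$ one has $Q^2=\sqrt3/\cosh(2\sqrt2x)$ and $K_1=\frac{3\pi^2}{16}\|Q\|_2^3$.
\end{remark}

\begin{remark}
The condition $N\leq15$ enters only through Dodson's classification at the ground state mass (Theorem \ref{T:B} below). Our proof gives \eqref{asympt} in any dimension where that classification holds. We do not prove uniqueness of the maximizer for large mass, and we do not estimate $I(\delta)$ as $\delta\to\infty$ in the defocusing case.
\end{remark}

For the linear equation, maximizers exist in all dimensions \cite{Shao} and are Gaussians for $N=1,2$ \cite{Fo,HZ}. Negro \cite{Ne} adapted the small data analysis of \cite{DMR} to the cubic wave equation. The question of the size of $I(\delta)$ was raised by Tao, Visan and Zhang \cite[\S1]{TVZ}. The closest precedent for Theorem \ref{T:asympt} is due to Duyckaerts and Merle \cite{DM}, who found a logarithmic divergence at the threshold of energy-critical equations. Ma \cite{Ma} extended their result to intercritical powers. We know of no earlier existence result for \eqref{CP} beyond small mass, and of no earlier determination of the rate in \eqref{asympt}.

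The main ingredient of Theorem \ref{T:main} is that two scattering solutions can always be merged with a strict gain. They need not be maximizers, and no regularity or decay is assumed.

\begin{theo}\label{T:glue}
Let $N\geq1$, $\gamma=\pm1$, and let $u_1,u_2$ be nonzero solutions of \eqref{CP} with $S(u_1),S(u_2)<\infty$. There is a solution $U$ such that
\[
M(U)=M(u_1)+M(u_2),\qquad S(u_1)+S(u_2)<S(U)<\infty .
\]
\end{theo}

Deriving a strict inequality from the interaction of two distant pieces is a familiar step in the concentration-compactness method \cite{Li}. Here the overlap of the two waves increases $S$, but each wave also perturbs the other, and this second effect has no sign. We choose the relative position and velocity at random, so that most of the interaction occurs after both waves have dispersed. On average, the second effect is then negligible compared with the first.

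The upper bound in Theorem \ref{T:asympt} comes from a Riccati inequality for a truncated virial functional. The corresponding equation is known from formal modulation theory, see \cite{FP}. Virial estimates near $Q$ are central in \cite{MR,RS} and, with a frequency cut-off, in \cite{Dthr}. We replace the generator of dilations by an operator of order zero, in the spirit of Doi's proof of local smoothing \cite{Doi}. This lets us work in $L^2$ without losing the sharp constant.

Section \ref{S:exist} deduces Theorem \ref{T:main} from Theorem \ref{T:glue}. Theorem \ref{T:asympt} is proved in Section \ref{S:estimate} and, independently, Theorem \ref{T:glue} in Section \ref{S:glue}. The appendix treats the modulation parameters.

\subsection*{Notation}
We write $F(z)=|z|^{p-2}z$, and $F'$ for its real differential. We set $(f,g)=\re\int f\bar g\,dx$, and $\la f,g\ra$ is the same pairing in space-time. As usual $\la y\ra=(1+|y|^2)^{1/2}$. For a set of times $J$, $L^p(J)$ means $L^p(J\times\RR^N)$ and $S_J(u)=\|u\|_{L^p(J)}^p$.

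\section{Existence of a maximizer for all masses}\label{S:exist}

\subsection{Perturbation and profile decomposition}
We use two standard results.

\begin{lemma}\label{L:stab}
For every $A>0$ there are $\eps_0,C>0$ with the following property. Let $J\ni0$ be an interval, let $\tilde u\in C(J,L^2)$ satisfy $\|\tilde u\|_{L^p(J)}\leq A$, and let $Y$ be $L^1(J,L^2)$ or $L^{p'}(J)$. If
\[
\eps:=\|f-\tilde u(0)\|_2+\big\|i\partial_t\tilde u+\tfrac12\Delta\tilde u+\gamma F(\tilde u)\big\|_Y\leq\eps_0,
\]
then the solution $u$ of \eqref{CP} exists on $J$, and
\[
\|u-\tilde u\|_{L^\infty(J,L^2)}+\|u-\tilde u\|_{L^p(J)}\leq C\eps .
\]
\end{lemma}

This follows from the Strichartz estimates and the bound $|F(a)-F(b)|\lesssim(|a|+|b|)^{p-2}|a-b|$, after cutting $J$ into intervals on which $\tilde u$ is small in $L^p$. See \cite[\S3]{TVZ}.

The next lemma is the nonlinear form of the profile decomposition of \cite{MV,CK,BV}, see \cite[\S2.1]{DMR}. It applies because all the nonlinear profiles scatter, by Theorem \ref{T:A}.

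\begin{lemma}\label{L:profile}
Let $u_n$ be solutions with $M(u_n)=\delta^2<\delta_*^2$. After extraction, there are solutions $V^j$, $j\geq1$, possibly zero, and transformations $\Gamma_n^j$ of the form \eqref{sym} such that
\[
\sum_jM(V^j)\leq\delta^2,\qquad \lim_nS(u_n)=\sum_jS(V^j),
\]
and, for every $j$, $\|u_n(0)-\Gamma_n^j(V^j)(0)\|_2^2\to\delta^2-M(V^j)$.
\end{lemma}

\subsection{Proof of Theorem \ref{T:main}}
Taking suprema in Theorem \ref{T:glue} gives
\begin{equation}\label{weak}
I(\alpha)+I(\beta)\leq I\big(\sqrt{\alpha^2+\beta^2}\big)\qquad\text{for }\alpha^2+\beta^2<\delta_*^2 .
\end{equation}
Since $I$ is positive and finite on $(0,\delta_*)$, it is strictly increasing there.

Apply Lemma \ref{L:profile} to a maximizing sequence, so that $I(\delta)=\sum_jS(V^j)$. Suppose that two profiles, say $V^1$ and $V^2$, are nonzero, and let $U$ be obtained from them by Theorem \ref{T:glue}. By \eqref{weak} and monotonicity, $S(U)+\sum_{j=3}^kS(V^j)\leq I(\delta)$ for all $k$. Letting $k\to\infty$ gives $S(U)\leq S(V^1)+S(V^2)$, a contradiction.

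Hence exactly one profile, say $V^1$, is nonzero, and $S(V^1)=I(\delta)$. Strict monotonicity forces $M(V^1)=\delta^2$. So $V^1$ is a maximizer, and $u_n(0)-\Gamma^1_n(V^1)(0)\to0$ in $L^2$. By Lemma \ref{L:stab}, $(\Gamma_n^1)^{-1}u_n\to V^1$ in $L^\infty_tL^2_x\cap L^p_{t,x}$. Finally, Theorem \ref{T:glue} applied to maximizers for $I(\alpha)$ and $I(\beta)$ gives \eqref{strict}.\qed

\section{Estimate of the maximum near the ground state mass}\label{S:estimate}

In this section $\gamma=1$, and
\[
\eps=\|Q\|_2^2-\delta^2>0,\quad V_Q=\|yQ\|_2^2,\quad W=Q^{p-2},\quad\Lambda=y\cdot\nabla+\tfrac N2 .
\]
Recall that $Q$ decays exponentially and $|\partial^\alpha Q|\leq C_\alpha Q$, so that $W$ is a Schwartz function. Let $G$ be the group of unitary maps
\[
gf(x)=\lambda^{-\frac N2}e^{i\theta+ix\cdot\xi_0}f\Big(\frac{x-x_0}\lambda\Big),
\]
and let $d(f)=\inf_{g\in G}\|f-gQ\|_2$. Let $\Sigma=\{f\in H^1:xf\in L^2\}$. The main step is the following estimate, valid in every dimension.

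\begin{prop}\label{P:passage}
For every $\kappa\in(0,1)$ there are $\alpha,C>0$ with the following property. Let $u$ be a solution with $u(0)\in\Sigma$ and $M(u)=\|Q\|_2^2-\eps$. If $d(u(t))\leq\alpha$ for all $t$ in a compact interval $J$, then
\[
S_J(u)\leq\frac{1+\kappa}{1-\kappa}\,\frac{K_N}{\sqrt\eps}+C .
\]
\end{prop}

We prove the lower bound of Theorem \ref{T:asympt} in \S\ref{SS:lower}, and reduce the upper bound to Proposition \ref{P:passage} in \S\ref{SS:reduction}. The proposition is proved in \S\ref{SS:mod}--\S\ref{SS:virial}.

\subsection{The lower bound}\label{SS:lower}
Let $E(f)=\frac12\|\nabla f\|_2^2-\frac2p\|f\|_p^p$ be the conserved energy. The Pohozaev identities give $E(Q)=0$ and $\|Q\|_p^p=\frac{N+2}2\|Q\|_2^2$. We use the variational characterization of $Q$ \cite{W86,HK}: if $\|v_n\|_2\to\|Q\|_2$, $\|\nabla v_n\|_2=\|\nabla Q\|_2$ and $E(v_n)\to0$, then $e^{i\theta_n}v_n(\cdot+x_n)\to Q$ in $H^1$ for some $\theta_n,x_n$.

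Let $u^\eps$ be the solution with data $aQ$, where $a=\delta/\|Q\|_2$. Its energy is
\[
E=\tfrac2p(a^2-a^p)\|Q\|_p^p=\eps(1+o(1)),
\]
and the virial identity reads $\|xu^\eps(t)\|_2^2=a^2V_Q+2Et^2$. Fix $\sigma\in\RR$ and let $f^\eps=u^\eps(\sigma/\sqrt\eps)$. Then $\|xf^\eps\|_2^2\to V_Q+2\sigma^2$ as $\eps\to0$.

By the uncertainty principle, $\lambda_\eps=\|\nabla Q\|_2/\|\nabla f^\eps\|_2$ is bounded. Hence $v^\eps=\lambda_\eps^{N/2}f^\eps(\lambda_\eps\cdot)$ has energy $\lambda_\eps^2E\to0$, and it tends to $Q$ in $H^1$ up to phases and translations. Among the translates of $Q$, the centered one has the least second moment. So Fatou's lemma gives $\liminf\|yv^\eps\|_2^2\geq V_Q$. The product $\|f\|_p^p\|xf\|_2^2$ is scale invariant, and therefore
\[
\liminf_{\eps\to0}\|f^\eps\|_p^p\geq\frac{\|Q\|_p^pV_Q}{V_Q+2\sigma^2}.
\]
Integrating in $\sigma$ and using Fatou's lemma again, we get $\liminf\sqrt\eps\,S(u^\eps)\geq K_N$.

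\subsection{Reduction of the upper bound}\label{SS:reduction}

\begin{exttheo}[Dodson \cite{Dthr}]\label{T:B}
Let $N\leq15$. A solution with mass $\|Q\|_2^2$ and $S_{\{t\geq0\}}(u)=\infty$ is, up to \eqref{sym}, either $e^{it}Q$ or its pseudo-conformal transform.
\end{exttheo}

In the second case $S_{\{t\leq0\}}(u)<\infty$. So if $S$ is infinite in both time directions, then $d(u(0))=0$.

\begin{lemma}\label{L:close}
Let $N\leq15$ and $\alpha>0$. There is $A>0$ such that $d(u(t_0))\leq\alpha$ whenever $M(u)<\|Q\|_2^2$, $S_{\{t\leq t_0\}}(u)\geq A$ and $S_{\{t\geq t_0\}}(u)\geq A$.
\end{lemma}

\begin{proof}
Otherwise there are $u_n,t_n$ with $d(u_n(t_n))>\alpha$ for which both integrals tend to infinity. By Theorem \ref{T:A}, $M(u_n)$ tends to the critical mass $\|Q\|_2^2$. For such a sequence, the Palais--Smale property \cite[Proposition 2.1]{TVZ} states that $g_nu_n(t_n)$ converges in $L^2$ along a subsequence, for some $g_n\in G$. The limit $f$ has mass $\|Q\|_2^2$, and $d(f)\geq\alpha$. By Lemma \ref{L:stab}, the solution with data $f$ has infinite $S$ in both time directions. This contradicts Theorem \ref{T:B}.
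\end{proof}

By density and Lemma \ref{L:stab}, we may restrict the supremum defining $I(\delta)$ to data in $\Sigma$. Given $\kappa$, take $\alpha$ from Proposition \ref{P:passage} and $A$ from Lemma \ref{L:close}. If $S(u)>2A$, choose $J=[t_1,t_2]$ with $S_{\{t\leq t_1\}}(u)=S_{\{t\geq t_2\}}(u)=A$. The proposition applies on $J$. Thus
\[
I(\delta)\leq\frac{1+\kappa}{1-\kappa}\frac{K_N}{\sqrt\eps}+C+2A .
\]
Letting $\eps\to0$ and then $\kappa\to0$ gives the upper bound in \eqref{asympt}.

\subsection{Modulation}\label{SS:mod}
For $\eta=\eta_1+i\eta_2$ we write
\begin{gather*}
L_+=-\tfrac12\Delta+1-(p-1)W,\qquad L_-=-\tfrac12\Delta+1-W,\\
\cL\eta=L_+\eta_1+iL_-\eta_2,\qquad\cN(\eta)=F(Q+\eta)-F(Q)-F'(Q)\eta .
\end{gather*}
We will impose the orthogonality conditions
\begin{equation}\label{ortho}
(\eta_2,Q)=(\eta_1,|y|^2Q)=(\eta_1,y_jQ)=(\eta_2,\partial_jQ)=0,\qquad1\leq j\leq N .
\end{equation}
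The next lemma is proved in Appendix \ref{A:mod}. Its constants depend only on $N$.

\begin{lemma}\label{L:mod}
In the setting of Proposition \ref{P:passage}, with $\alpha$ small, one can write $u(t)=g(t)(Q+\eta)$ on $J$, where $g\in C^1(J,G)$, $\eta$ satisfies \eqref{ortho}, and $\|\eta\|_2\lesssim\alpha$. Let $\lambda(t)$ be the scale of $g(t)$, and define a new time $s\in[0,L]$ by $ds=\lambda^{-2}dt$. Then $\eta\in C_s(\Sigma)\cap C_s^1(\Sigma')$, and
\begin{equation}\label{eqeta}
i\partial_s\eta=\cL\eta-\cN(\eta)+i\cD(Q+\eta),\quad\cD=i\mu_1+\mu_2\Lambda+\mu_3\cdot\nabla+i\mu_4\cdot y,
\end{equation}
with real coefficients satisfying $|\mu|\lesssim\|\eta\|_2+\|\cN(\eta)\|_{p'}$. Moreover, let $\nu(s)=\|\eta(s)\|_2+\|\eta(s)\|_p$. For every interval $K\subset[0,L]$ of length at most $1$,
\begin{equation}\label{unit}
\Big(\int_K\nu^p\,ds\Big)^{1/p}\lesssim\inf_{s\in K}\|\eta(s)\|_2 .
\end{equation}
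\end{lemma}

We recall from \cite{W85,Kw} that $L_+\Lambda Q=-2Q$, that $L_+\geq0$ on $Q^\perp$, and that $\ker L_+$ is spanned by the $\partial_jQ$. If $h\perp Q$ and $(L_+h,h)=0$, then $L_+h\in\RR Q$, so $h$ is a combination of $\Lambda Q$ and the $\partial_jQ$. Also $(L_-h,h)=\frac12\int Q^2|\nabla(h/Q)|^2$. It follows that, for $\eta\in H^1$ satisfying \eqref{ortho} and $(\eta,Q)=0$,
\begin{equation}\label{pos}
(L_+\eta_1,\eta_1)>0\text{ unless }\eta_1=0,\qquad(L_-\eta_2,\eta_2)>0\text{ unless }\eta_2=0 .
\end{equation}
Define
\[
\ell(\eta)=2(\Lambda Q,i\eta)=\int Q^2\,y\cdot\nabla(\eta_2/Q).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\ell(\eta)^2\leq2V_Q\,(L_-\eta_2,\eta_2).
\end{equation}

\subsection{A truncated quadratic form}
We say that a pseudodifferential operator has order $(k,l)$ if its symbol satisfies
\[
|\partial_y^a\partial_\xi^b\sigma(y,\xi)|\leq C_{ab}\la y\ra^{k-|a|}\la\xi\ra^{l-|b|}.
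\]
Orders add under composition, and a commutator has the order of the product minus $(1,1)$ \cite[\S18.5]{Ho}. Operators of order $(0,0)$ are bounded on $\Sigma$, and on $L^r$ for $1<r<\infty$ \cite[Ch.~VI]{St}. All these bounds depend only on the constants $C_{ab}$.

For $R\geq1$, let $\phi_R=R^2\la y/R\ra$, $m_R=(1-R^{-2}\Delta)^{-1/4}$ and
\[
\cA_R=m_R\big(\nabla\phi_R\cdot\nabla+\tfrac12\Delta\phi_R\big)m_R,\qquad B_R=[\cA_R,W]-y\cdot\nabla W-2W .
\]
The operator $\cA_R$ is skew-adjoint and preserves real functions. It has order $(0,0)$ for each fixed $R$. Uniformly in $R$, the operators $m_R$, $\cA_R$ and $B_R$ have orders $(0,0)$, $(1,1)$ and $(-2,0)$ respectively. For a Schwartz function $h$ we have $\cA_Rh\to\Lambda h$ in the Schwartz space as $R\to\infty$, and hence $B_Rh\to-2Wh$. Therefore
\begin{equation}\label{Bconv}
\la y\ra B_R\la y\ra\longrightarrow-2\la y\ra^2W\quad\text{strongly on }L^2,\text{ with bounded norms.}
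\end{equation}
We have $\nabla^2\phi_R\geq\la y/R\ra^{-3}\mathrm{Id}$ and $|\Delta^2\phi_R|\lesssim R^{-2}$. Since $m_R$ commutes with $\Delta$, integration by parts gives, with $\zeta=m_R\eta$,
\begin{equation}\label{mor}
\begin{aligned}
(\cA_R\eta,-\Delta\eta)&=\int\nabla^2\phi_R(\nabla\zeta,\nabla\bar\zeta)-\frac14\int\Delta^2\phi_R|\zeta|^2\\
&\geq\int\la y/R\ra^{-3}|\nabla\zeta|^2-CR^{-2}\|\eta\|_2^2 .
\end{aligned}
\end{equation}
The following form is a truncated version of $2(\cL\eta,\eta)$:
\[
\cH_R(\eta)=\int\la y/R\ra^{-3}|\nabla m_R\eta|^2+2\|\eta\|_2^2+(p-1)(B_R\eta_1,\eta_1)+(B_R\eta_2,\eta_2).
\]

\begin{lemma}\label{L:coer}
For every $\kappa\in(0,1)$ there are $c,R_0>0$ such that, for all $R\geq R_0$ and all $\eta\in H^1$ satisfying \eqref{ortho},
\[
\cH_R(\eta)\geq(1-\kappa)\frac{\ell(\eta)^2}{V_Q}+c\|\eta\|_2^2-\frac1c(\eta,Q)^2 .
\]
\end{lemma}

\begin{proof}
If not, there are $R_n\to\infty$ and $\eta^n$ satisfying \eqref{ortho}, with $\|\eta^n\|_2=1$ and
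\begin{equation}\label{contra}
\cH_{R_n}(\eta^n)+n(\eta^n,Q)^2\leq(1-\kappa)\ell(\eta^n)^2/V_Q+1/n .
\end{equation}
The $B_{R_n}$ are uniformly bounded on $L^2$. So $(\eta^n,Q)\to0$, and the gradient term of $\cH_{R_n}(\eta^n)$ is bounded. After extraction $\eta^n\rightharpoonup\eta$ in $L^2$, and then also $m_{R_n}\eta^n\rightharpoonup\eta$. The limit satisfies \eqref{ortho} and $(\eta,Q)=0$. Lower semicontinuity on balls gives
\[
\|\nabla\eta\|_2^2\leq\liminf_n\int\la y/R_n\ra^{-3}|\nabla m_{R_n}\eta^n|^2 .
\]

Let $\chi\in C_c^\infty$. The commutators $[m_{R_n},\chi]$ are uniformly bounded from $L^2$ to $H^1$, so $m_{R_n}(\chi\eta^n)$ is bounded in $H^1$. Since $\la\xi\ra\la\xi/R\ra^{-1/2}\geq\la\xi\ra^{1/2}$, the sequence $\chi\eta^n$ is bounded in $H^{1/2}$. Hence $\la y\ra^{-1}\eta^n\to\la y\ra^{-1}\eta$ strongly in $L^2$. By \eqref{Bconv}, $(B_{R_n}\eta^n_k,\eta^n_k)\to-2\int W\eta_k^2$ for $k=1,2$.

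Passing to the limit in \eqref{contra} and using \eqref{CS}, we find
\[
\big(1-\|\eta\|_2^2\big)+(L_+\eta_1,\eta_1)+\kappa(L_-\eta_2,\eta_2)\leq0 .
\]
The three terms are nonnegative, so all vanish. By \eqref{pos} this gives both $\eta=0$ and $\|\eta\|_2=1$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{P:passage}}\label{SS:virial}
Let $\eta$ be given by Lemma \ref{L:mod}, with $\|\eta\|_2\leq1$, and set
\[
\cP(s)=\ell(\eta)+(\cA_R\eta,i\eta),\qquad q=2+\tfrac1N .
\]
Note that $2<q<p$ and $q\leq3$.

\smallskip\noindent\emph{Step 1. Bounds on the nonlinear term.}
We expand $F$ around $Q$ in the region $|\eta|\leq Q/2$, and estimate each term separately elsewhere. This gives $|\cN(\eta)|\lesssim Q^{p-q}|\eta|^{q-1}+|\eta|^{p-1}$, so that
\begin{equation}\label{Nbound}
\|\cN(\eta)\|_{p'}\lesssim\nu^{q-1}+\nu^{p-1}.
\end{equation}
In the same way, with $r=\max(q,p-1)\in[q,p)$,
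\[
\Big|\re\cN(\eta)-\tfrac{p-2}2Q^{p-3}\big((p-1)\eta_1^2+\eta_2^2\big)\Big|\lesssim Q^{p-1-q}|\eta|^q+Q^{p-1-r}|\eta|^r .
\]
Now $|\Lambda Q|\lesssim\la y\ra Q$, the function $\la y\ra Q^{p-r}$ is bounded, and $(p-2)Q^{p-3}\Lambda Q=y\cdot\nabla W+2W$. Thus
\begin{equation}\label{Nquad}
2(\Lambda Q,\cN(\eta))=\int(y\cdot\nabla W+2W)\big((p-1)\eta_1^2+\eta_2^2\big)+O(\nu^q+\nu^p).
\end{equation}

\smallskip\noindent\emph{Step 2. The derivative of $\cP$.}
We have $\cP'=2(\Lambda Q+\cA_R\eta,\,i\partial_s\eta)$, into which we insert \eqref{eqeta}. Conservation of mass reads
\begin{equation}\label{mass}
-2(\eta,Q)=\eps+\|\eta\|_2^2 .
\end{equation}
The terms containing $\cL$ are therefore
\begin{align*}
2(\Lambda Q,\cL\eta)&=-4(Q,\eta)=2\eps+2\|\eta\|_2^2,\\
2(\cA_R\eta,\cL\eta)&=(\cA_R\eta,-\Delta\eta)+(p-1)([\cA_R,W]\eta_1,\eta_1)+([\cA_R,W]\eta_2,\eta_2).
\end{align*}
One term containing $\cN$ is given by \eqref{Nquad}. For the other, \eqref{Nbound} and the boundedness of $\cA_R$ on $L^p$ give $|(\cA_R\eta,\cN(\eta))|\leq C_R(\nu^q+\nu^p)$.

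It remains to treat the terms containing $\cD$. First, $(\Lambda Q,i\cD Q)=-(\Lambda Q,\mu_1Q+\mu_4\cdot yQ)=0$. Next, $i\cD$ is symmetric, so
\[
(\Lambda Q,i\cD\eta)+(\cA_R\eta,i\cD Q)=(\eta,i[\cD,\Lambda]Q)+(\eta,i(\Lambda-\cA_R)\cD Q).
\]
Here $i[\cD,\Lambda]Q=i\mu_3\cdot\nabla Q+\mu_4\cdot yQ$ is orthogonal to $\eta$ by \eqref{ortho}. The last term is at most $o_R(1)|\mu|\|\eta\|_2$ in absolute value, where $o_R(1)\to0$ as $R\to\infty$. Finally, $[\cD,\cA_R]$ has order $(0,0)$, and so
\[
2|(\cA_R\eta,i\cD\eta)|=|(i[\cD,\cA_R]\eta,\eta)|\leq C_R|\mu|\|\eta\|_2^2 .
\]
We add these contributions and use \eqref{mor}, \eqref{Nbound} and the bound on $\mu$. The result is
\begin{equation}\label{dP}
\cP'\geq2\eps+\cH_R(\eta)-o_R(1)\|\eta\|_2^2-C_R(\nu^q+\nu^p).
\end{equation}

\smallskip\noindent\emph{Step 3. The Riccati inequality.}
Take $c,R_0$ from Lemma \ref{L:coer}, and fix $R\geq R_0$ so that $o_R(1)\leq c/4$ in \eqref{dP}. By \eqref{mass}, $(\eta,Q)^2\lesssim\alpha(\eps+\|\eta\|_2^2)$. Also $|\cP^2-\ell(\eta)^2|\leq C_R\alpha\|\eta\|_2^2$. For small $\alpha$ we obtain
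\[
\cP'\geq(1-\kappa)\Big(2\eps+\frac{\cP^2}{V_Q}\Big)+\frac c2\|\eta\|_2^2-C_R(\nu^q+\nu^p).
\]
On an interval $K$ of length $1$, \eqref{unit} gives $\int_K(\nu^q+\nu^p)\lesssim\alpha^{q-2}\int_K\|\eta\|_2^2$. For small $\alpha$, the sum of the last two terms above thus has a nonnegative integral over $K$.

Suppose $L>1$, and let $P(s)=\int_s^{s+1}\cP$ for $s\in[0,L-1]$. By Jensen's inequality,
\[
P'(s)=\int_s^{s+1}\cP'\geq(1-\kappa)\Big(2\eps+\frac{P(s)^2}{V_Q}\Big).
\]
It follows that
\[
(1-\kappa)(L-1)\leq\int_\RR\frac{dP}{2\eps+P^2/V_Q}=\pi\sqrt{\frac{V_Q}{2\eps}},
\]
and this bound is trivial if $L\leq1$. Using \eqref{unit} once more,
\[
S_J(u)=\int_0^L\|Q+\eta\|_p^p\,ds\leq(L+1)\big(\|Q\|_p+C\alpha\big)^p .
\]
For small $\alpha$ the last factor is at most $(1+\kappa)\|Q\|_p^p$, and the proposition follows.\qed

\section{Interaction of two scattering solutions}\label{S:glue}

We now prove Theorem \ref{T:glue}, by contradiction. Throughout this section we assume that
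\begin{equation}\label{H}
M(U)=M(u_1)+M(u_2),\ S(U)<\infty\ \Longrightarrow\ S(U)\leq S(u_1)+S(u_2)
\end{equation}
for every solution $U$. Implicit constants depend only on $N$, $u_1$ and $u_2$. We write $\Omega_T=\{|t|\geq T\}$.

\subsection{Preliminaries}

\subsubsection{Two competitors}
For $(x_0,\xi_0)\in\RR^{2N}$, let $y_t=x_0+t\xi_0$ and
\[
u=u_1,\qquad v(t,x)=e^{i\theta+ix\cdot\xi_0-\frac i2t|\xi_0|^2}u_2(t,x-y_t).
\]
We choose $\theta$ so that the real inner product $(u(0),v(0))$ vanishes. None of the quantities averaged below depends on $\theta$. Both functions $U_\pm=u\pm v$ have mass $M(u_1)+M(u_2)$ at $t=0$. They solve \eqref{CP} up to the errors $\gamma e_\pm$, where
\[
e_\pm=F(u\pm v)-F(u)\mp F(v),\qquad|e_\pm|\lesssim|u|^{p-2}|v|+|u||v|^{p-2}.
\]
The gain due to the overlap is measured by
\[
\cG=\iint\Psi(|u|,|v|),\qquad\Psi(a,b)=(a^2+b^2)^{p/2}-a^p-b^p .
\]
We have $0\leq\cG\lesssim1$, and $\Psi(a,b)>0$ for $a,b>0$.

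Suppose that $e_\pm$ are small in $L^1_tL^2_x$ or in $L^{p'}_{t,x}$. By Lemma \ref{L:stab}, the solutions with data $U_\pm(0)$ are global and have finite $S$. Write them as $U_\pm+w_\pm$. By convexity,
\[
|U_\pm+w_\pm|^p\geq|U_\pm|^p+p\re\big(F(U_\pm)\bar w_\pm\big),\qquad
\frac{|U_+|^p+|U_-|^p}2\geq(|u|^2+|v|^2)^{\frac p2}.
\]
Hence \eqref{H} implies
\begin{equation}\label{basic}
\cG\leq-\frac p2\sum_\pm\la F(U_\pm),w_\pm\ra .
\end{equation}

\subsubsection{Averaging in dimension $N\geq2$}\label{SS:avg}
Let $X_1,X_2$ be independent standard Gaussian vectors in $\RR^N$. For $N\geq2$ we take $x_0=RX_1$ and $\xi_0=X_2$, with $R$ large. The density of $y_t$ is then bounded by $C(R+|t|)^{-N}$. For $0<r\leq2$, Jensen's inequality gives
\begin{equation}\label{avg}
\EE\int|h(x)|\,|f(x\pm y_t)|^r\,dx\lesssim(R+|t|)^{-\frac{Nr}2}\|h\|_1\|f\|_2^r .
\end{equation}

\begin{lemma}\label{L:gain}
With this choice, $\liminf_{R\to\infty}R\,\EE\,\cG>0$.
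\end{lemma}

\begin{proof}
Let $f_j^R(s,x)=R^{N/2}|u_j(Rs,Rx)|$, and let $\rho_s>0$ be the density of $X_1+sX_2$. Since $\Psi$ is homogeneous of degree $p$ and $Np/2=N+2$,
\[
R\,\EE\,\cG=\int_\RR\iint\Psi\big(f_1^R(s,x),f_2^R(s,x')\big)\rho_s(x-x')\,dx\,dx'\,ds .
\]
The solution $u_j$ scatters forward in time to a linear solution with data $u_j^+\neq0$. By the large time asymptotics of the linear flow, for each $s>0$,
\[
f_j^R(s,\cdot)\longrightarrow s^{-N/2}\big|\widehat{u_j^+}(\cdot/s)\big|\quad\text{in }L^2,
\]
where the Fourier transform is unitary. By Fatou's lemma, the inner double integral has a positive lower limit for each $s>0$. Fatou's lemma in $s$ concludes the proof.
\end{proof}

For $N\geq2$ it is thus enough to deduce from \eqref{basic} that $R\,\EE\,\cG\to0$.

\subsection{The case $N\geq4$}
Let
\[
D_J=\big\||u|^{p-2}|v|+|u||v|^{p-2}\big\|_{L^1(J,L^2)} .
\]
We may apply \eqref{avg} with $r=2(p-2)=8/N\leq2$. Together with Minkowski's inequality, this gives
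\[
(\EE D_J^2)^{1/2}\lesssim\int_J(R+|t|)^{-2}dt .
\]
If $D_\RR$ is small, Lemma \ref{L:stab} gives $\|w_\pm\|_{L^p(J)}\lesssim D_J$ for $J=\RR$ and for $J=[-T,T]$. We split the right-hand side of \eqref{basic} at $|t|=T$ and get
\[
\cG\lesssim D_{[-T,T]}+\omega_TD_\RR+D_\RR^2,\qquad\omega_T=\sum_{j=1,2}\|u_j\|_{L^p(\Omega_T)}^{p-1}.
\]
Because of the last term, this also holds when $D_\RR$ is not small. Hence $\EE\,\cG\lesssim(T+1)R^{-2}+\omega_TR^{-1}$. Letting $R\to\infty$ and then $T\to\infty$ contradicts Lemma \ref{L:gain}.

\subsection{A duality estimate for $N\leq3$}
In low dimensions we need to use the cancellation between the two signs in \eqref{basic}.

For $h\in L^{p'}(\RR)$, let $w=\cT_uh\in L^p(\RR)$ be the solution of
\[
i\partial_tw+\tfrac12\Delta w+\gamma F'(u)w=h,\qquad w(0)=0 .
\]
Cutting $\RR$ into intervals on which $u$ is small in $L^p$, we see that $\cT_u$ is well defined and satisfies all non-endpoint inhomogeneous Strichartz estimates. In particular, there is a unique $z_u\in L^p(\RR)$ such that
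\[
\la F(u),\cT_uh\ra=\la z_u,h\ra\qquad\text{for all }h\in L^{p'}(\RR).
\]
If $h$ is supported in $\Omega_T$, so is $\cT_uh$. By duality, for all $T\geq0$,
\begin{align}
\|z_u\|_{L^\infty(\Omega_T,L^2)}&\lesssim\|u\|_{L^p(\Omega_T)}^{p-1},\label{z2}\\
\|z_u\|_{L^8(\Omega_T,L^4)}&\lesssim\|u\|_{L^6(\Omega_T)}^4\|u\|_{L^8(\Omega_T,L^4)}\qquad\text{if }N=1.\label{z4}
\end{align}
For \eqref{z4}, we used that $(8,4)$ and $(24/5,12)$ are admissible, and that the right-hand side bounds the norm of $F(u)$ in $L^{24/19}(\Omega_T,L^{12/11})$.

We define $z_v$ and $z_j=z_{u_j}$ in the same way. The symmetry mapping $u_2$ to $v$ does not act on time, and it maps $z_2$ to $z_v$. Thus $|z_v(t,x)|=|z_2(t,x-y_t)|$. Set $a=|u|+|z_u|$, $b=|v|+|z_v|$ and, for $J\subset\RR$,
\[
H_J=\int_J\int\big(a^{p-2}b^2+a^2b^{p-2}\big),\qquad\sigma_J=\|a\|_{L^p(J)}+\|b\|_{L^p(J)} .
\]
Note that $\sigma_J$ does not depend on $(x_0,\xi_0)$.

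\begin{lemma}\label{L:dual}
Let $N\leq3$ and $\Phi(\alpha,\beta)=\alpha\beta^2(\alpha+\beta)^{p-4}$. For all $(x_0,\xi_0)$ and all measurable $J\subset\RR$,
\begin{equation}\label{dual}
\cG\lesssim\iint\Big(|z_u|\Phi(|u|,|v|)+|z_v|\Phi(|v|,|u|)\Big)+\sigma_J^{p-2}H_J+H_{\RR\setminus J}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D=\|a^{p-2}b+ab^{p-2}\|_{L^{p'}(\RR)}$. Since $\frac1{p'}=\frac12+\frac{p-2}{2p}$, H\"older's inequality gives
\[
D^2\lesssim\sigma_J^{p-2}H_J+H_{\RR\setminus J}.
\]
As $\cG\lesssim1$, we may assume that $D$ is small. Then \eqref{basic} holds, and $\|e_\pm\|_{L^{p'}}+\|w_\pm\|_{L^p}\lesssim D$. Using $F(U_\pm)=F(u)\pm F(v)+e_\pm$, we get
\[
\sum_\pm\la F(U_\pm),w_\pm\ra=\la F(u),w_++w_-\ra+\la F(v),w_+-w_-\ra+O(D^2).
\]

The equation for $w_\pm$ can be written $w_\pm=-\gamma\cT_u(e_\pm+h_\pm)$, with
\[
h_\pm=F(U_\pm+w_\pm)-F(U_\pm)-F'(u)w_\pm .
\]
Since $p>3$, $F$ is $C^2$ and $|F''(z)|\lesssim|z|^{p-3}$. Hence
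\[
|h_\pm|\lesssim\big(|u|^{p-3}|v|+|v|^{p-2}\big)|w_\pm|+\big(|u|+|v|+|w_\pm|\big)^{p-3}|w_\pm|^2 .
\]
By H\"older's inequality and the definition of $D$, $|\la z_u,h_\pm\ra|\lesssim D^2$. The same argument applies with $\cT_v$, because $F'(-v)=F'(v)$. We obtain
\[
\sum_\pm\la F(U_\pm),w_\pm\ra=-\gamma\la z_u,e_++e_-\ra-\gamma\la z_v,e_+-e_-\ra+O(D^2).
\]

Now $e_++e_-=F(u+v)+F(u-v)-2F(u)$. Where $|v|\leq|u|$, this is $O(|u|^{p-3}|v|^2)$ by Taylor's formula. Where $|u|\leq|v|$, we write it as $F(v+u)-F(v-u)-2F(u)$, which is $O(|u||v|^{p-2})$. So $|e_++e_-|\lesssim\Phi(|u|,|v|)$. Exchanging $u$ and $v$ gives $|e_+-e_-|\lesssim\Phi(|v|,|u|)$, and \eqref{dual} follows.
\end{proof}

\subsection{The cases $N=2$ and $N=3$}
Here $p\leq4$, so $\Phi(\alpha,\beta)\leq\alpha\beta^{p-2}$. Take $J=\Omega_T$ in \eqref{dual} and average as in \S\ref{SS:avg}. By \eqref{avg} with $r=p-2=4/N$,
\[
\EE\,\cG\lesssim\int_\RR\frac{\|z_1(t)\|_2+\|z_2(t)\|_2}{(R+|t|)^2}\,dt+\frac{\sigma_{\Omega_T}^{p-2}}R+\frac T{R^2}.
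\]
By \eqref{z2}, the integral is $o(1/R)$. Letting $R\to\infty$ and then $T\to\infty$ again contradicts Lemma \ref{L:gain}.

\subsection{The case $N=1$}
In this case we make the two waves cross at high speed near a chosen time $t_0$. For $\tau\in(0,1)$, take
\[
x_0=R(\tau X_1-t_0X_2),\qquad\xi_0=RX_2 .
\]
Then $y_t$ is a centered Gaussian with standard deviation $R/k_\tau(t)$, where
\[
k_\tau(t)=\big(\tau^2+(t-t_0)^2\big)^{-1/2}.
\]
For $f,h\geq0$, monotone convergence gives
\begin{equation}\label{avg1}
\lim_{R\to\infty}\sqrt{2\pi}R\;\EE\iint f(t,x)h(t,x-y_t)=\int k_\tau(t)\|f(t)\|_1\|h(t)\|_1\,dt .
\end{equation}
Let
\[
\beta(t)=\sum_j\|u_j(t)\|_4,\qquad\zeta(t)=\sum_j\|z_j(t)\|_4,\qquad\rho(t)=\sum_j\|z_j(t)\|_2 .
\]
Then $\beta,\zeta\in L^8_t$ and $\rho\in L^\infty_t$. As $p=6$, we have $\Psi(|u|,|v|)=3|u|^4|v|^2+3|u|^2|v|^4$ and $\Phi(|u|,|v|)\lesssim|u|^3|v|^2+|u||v|^4$. We apply \eqref{avg1} to each term of \eqref{dual}. Since both masses are positive and conserved, this yields
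\begin{equation}\label{one}
\int k_\tau\beta^4\lesssim\int k_\tau(\zeta\beta^3+\rho\beta^4)+\sigma_J^4\int_Jk_\tau(\beta+\zeta)^4+\int_{\RR\setminus J}k_\tau(\beta+\zeta)^4,
\end{equation}
with a constant independent of $\tau$, $t_0$ and $J$.

The kernel $k_\tau/(2|\log\tau|)$ is symmetric decreasing about $t_0$. As $\tau\to0$, its integral over any bounded open interval containing $t_0$ tends to $1$, and its $L^2$ norm outside that interval tends to $0$. So its integral against a function $h\in L^2_t$ tends to $h(t_0)$ whenever $t_0$ is a Lebesgue point of $h$.

Let $t_0$ be a Lebesgue point of the $L^2$ functions $\beta^4$, $\zeta\beta^3+\rho\beta^4$ and $(\beta+\zeta)^4$. Take $J=(t_0-r,t_0+r)$. Divide \eqref{one} by $2|\log\tau|$, let $\tau\to0$, and then let $r\to0$, so that $\sigma_J\to0$. We conclude that
\[
\beta^4\lesssim\zeta\beta^3+\rho\beta^4\qquad\text{almost everywhere.}
\]
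By \eqref{z2}, the last term can be absorbed on $\Omega_T$ for large $T$. Then $\beta\lesssim\zeta$ almost everywhere on $\Omega_T$, and \eqref{z4} gives
\[
\|\beta\|_{L^8_t(\Omega_T)}\lesssim\Big(\sum_j\|u_j\|_{L^6(\Omega_T)}^4\Big)\|\beta\|_{L^8_t(\Omega_T)} .
\]
For large $T$ this forces $\beta=0$ almost everywhere on $\Omega_T$, which contradicts conservation of mass. Theorem \ref{T:glue} is now proved in all dimensions.\qed

\appendix
\section{Choice of the modulation parameters}\label{A:mod}

We prove Lemma \ref{L:mod}. For $\eta=g^{-1}f-Q$, the conditions \eqref{ortho} read
\[
(f,gZ)=(Q,Z)\qquad\text{for }Z\in\{iQ,\ |y|^2Q,\ y_jQ,\ i\partial_jQ\}.
\]
These equations are smooth in $(g,f)\in G\times L^2$, since the $Z$ are Schwartz functions. The tangent space to $GQ$ at $Q$ has the basis $iQ$, $\Lambda Q$, $\partial_jQ$, $iy_jQ$. The matrix of its inner products with the $Z$ is diagonal, with entries
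\begin{equation}\label{matrix}
\|Q\|_2^2,\qquad-V_Q,\qquad-\tfrac12\|Q\|_2^2,\qquad-\tfrac12\|Q\|_2^2 .
\end{equation}
By the implicit function theorem, for $f$ near $Q$ there is a unique solution $g$ near the identity, and its distance to the identity is $O(\|f-Q\|_2)$. Moreover, $gQ$ can be close to $Q$ only if $g$ is close to the identity. Using the action of $G$, we see that every $f$ with small $d(f)$ has a unique decomposition $f=g(Q+\eta)$ with $\eta$ small and satisfying \eqref{ortho}, and that $\|\eta\|_2\lesssim d(f)$.

Since $u\in C_t(\Sigma)\cap C^1_t(H^{-1})$, the functions $(t,g)\mapsto(u(t),gZ)$ are $C^1$. So $g(t)$ is $C^1$. The generators of $G$ map $\Sigma$ to $\Sigma'$, which gives the stated regularity of $\eta$. Changing variables in \eqref{CP} gives \eqref{eqeta}. We pair \eqref{eqeta} with each $iZ$ and use $(\partial_s\eta,Z)=0$ and \eqref{matrix}. This yields
\[
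|\mu|\lesssim\|\eta\|_2+\|\cN(\eta)\|_{p'}+|\mu|\|\eta\|_2,
\]
and the last term is absorbed for small $\alpha$.

To prove \eqref{unit}, fix $s_0\in K$ and let $\eta_0=\|\eta(s_0)\|_2$. The symmetries \eqref{sym} do not change $\eta$ as a function of $s$. We may thus assume that $s_0$ corresponds to $t=0$ and that $g(0)$ is the identity. By Lemma \ref{L:stab}, $u-e^{it}Q$ is $O(\eta_0)$ in $L^\infty_tL^2_x\cap L^p_{t,x}$ on $[-2,2]$. On this interval, therefore, $g(t)=e^{it}\tilde g(t)$ with $\tilde g(t)$ at distance $O(\eta_0)$ from the identity. In particular $\lambda$ is close to $1$, and $K$ corresponds to a subinterval of $[-2,2]$. Finally,
\[
\eta=g^{-1}(u-e^{it}Q)+(\tilde g^{-1}Q-Q)
\]
shows that $\nu\lesssim\|u(t)-e^{it}Q\|_p+\eta_0$, which gives \eqref{unit}.\qed

\end{document}
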